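\documentclass[a4paper,12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator*{\av}{mean}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\q}{\mathfrak q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\Om}{\Omega}

\begin{document}

\noindent{\large\textbf{The Effective Potential of an Arbitrary Magnetic Field: a Hardy Inequality, Its Converse, and Bound States in Waveguides}}
\begin{center}
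Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
To every magnetic field in $\R^d$ we assign an explicit potential $W\ge0$, built from the fluxes through triangles. We prove that the magnetic Laplacian and $-\Delta+W$ are spectrally equivalent: up to constants depending only on $d$, they have the same Hardy weights and the same number of bound states in every external potential. The vector potential need only be locally integrable. This gives a necessary and sufficient condition, in terms of fluxes, for a magnetic Schr\"odinger operator to have purely discrete spectrum. For a strip with a Neumann window and a field vanishing near the walls, it gives two-sided bounds on the number of bound states and on the critical length of the window.
\end{abstract}

\section{Introduction}

A Dirichlet strip acquires a bound state as soon as a Neumann window is opened in its boundary \cite{BGRS,ESTV}. Borisov, Ekholm and Kova\v r\'{\i}k \cite{BEK} found that a local magnetic field removes this state if the window is short. Similar effects occur for deformed strips \cite{EK} and leaky wires \cite{BE}, whereas a strong uniform field can leave bound states in place \cite{BLRR}. The reason for the removal is a Hardy inequality, which says that the field repels at least as much as a certain positive potential. In \cite{BEK} that potential is read off from the fluxes through concentric discs. It records only a part of the field, and the resulting conditions for absence and for presence of eigenvalues are far apart.

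Behind this gap there is a general question: which scalar potential, if any, has the same effect as a given magnetic field? Lower bounds of Hardy type are known for Aharonov--Bohm fields \cite{LW,Ba} and for various regular fields \cite{We,BLS,CK}. The question is also central to the problem of magnetic bottles \cite{AHS}, that is, of deciding which fields make the resolvent compact. The size of the field does not decide this \cite{Du,Iw}. Two-sided answers in terms of the field are known when it is polynomial or satisfies derivative or reverse H\"older conditions \cite{HM,MN,Sh1,Sh2}; see \cite{Po} for less regular fields subject to a directional assumption. Kondratiev and Shubin \cite{KS} obtained sufficient conditions through several effective potentials. The closest results for general fields are the criteria of Kondratiev, Maz'ya and Shubin. These are necessary and sufficient, but the field enters them through the lowest magnetic Neumann eigenvalues of cubes \cite{KMS1} or through a minimisation over gauges \cite{KMS2}. So a magnetic variational problem remains to be solved.

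We answer the question, up to constants depending only on the dimension, for all fields. The answer is the potential $W$ in (\ref{W}) below, an integral of the fluxes through all triangles with a given vertex. We prove a Hardy inequality with the weight $W$, and we prove a converse, which shows that $W$ misses nothing. No smoothness, sign, doubling or decay condition is imposed. To our knowledge, no such formula was available before. The constants that we obtain are not sharp.

The converse is the main step. It requires a good gauge for a field whose fluxes are controlled only modulo $2\pi$ and only on average. We construct a vector-valued gauge by averaging parallel transport on smaller and smaller scales. Its second differences obey a pointwise contracting recursion whose source term is the flux. A random projection then reduces the number of components to two.

Several ingredients have classical models. Second differences and square functions describe Sobolev spaces \cite{St,Do}, and transport along segments has been used to describe magnetic ones \cite{NPSV}. Vector-valued gauges underlie universal connections \cite{NR}. A scale by scale choice of gauge from holonomies appears in lattice Yang--Mills theory \cite{Ch}. That a short window acts with strength $l^2$ goes back to \cite{EV}.

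Section 2 contains the definitions and the results. The Hardy inequality and its converse are proved in Section 3, and their spectral consequences in Section 4. Sections 5 and 6 treat the waveguide.

\section{Statement of the problem and the main results}

Let $d\ge2$ and $A\in L^1_{loc}(\R^d;\R^d)$. We write $D=\nabla+\ii A$, so that $|Du|=|(-\ii\nabla+A)u|$. For almost all $x,y,z$, let $\Phi(x,y,z)$ be the circulation of $A$ along the boundary of the triangle with these vertices. This is the flux of the field $B=dA$ through the triangle. The \emph{effective potential} of the field is
\begin{equation}\label{W}
W(x):=\int_{\R^d}\int_{\R^d}
\frac{\bigl|\ee^{\ii\Phi(x,x+h,x+y)}-1\bigr|^2}{(|h|^2+|y|^2)^{d+1}}\,dh\,dy\in[0,+\infty].
\end{equation}
We compare the quadratic forms
\[
\h_A[u]:=\int|Du|^2\,dx,\qquad
\h_W[v]:=\int\bigl(|\nabla v|^2+W|v|^2\bigr)\,dx .
\]
Their domains $\cC_A$ and $\cC_W$ consist of the bounded, compactly supported functions in the Sobolev space $W^{1,1}(\R^d)$ on which the respective form is finite.

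\begin{theorem}\label{th1}
There is a constant $C$, depending only on $d$, such that the following holds for every $A\in L^1_{loc}$.
\begin{enumerate}
\item[(1)] If $u\in\cC_A$, then $|u|\in\cC_W$ and
\[
\int\bigl(|\nabla|u||^2+W|u|^2\bigr)\,dx\le C\int|Du|^2\,dx .
\]
\item[(2)] If $v\in\cC_W$, then there are $u_1,u_2\in\cC_A$ with $|u_1|^2+|u_2|^2=|v|^2$ almost everywhere and
\[
\int\bigl(|Du_1|^2+|Du_2|^2\bigr)\,dx\le C\int\bigl(|\nabla v|^2+W|v|^2\bigr)\,dx .
\]
\end{enumerate}
\end{theorem}

For a quadratic form $\q$, let $N(\q)$ be the supremum of the dimensions of the subspaces on which $\q$ is negative definite. If $\q$ is semibounded and closable, this is the dimension of the negative spectral subspace of the associated operator. We write $\q+V$ for the form $\q[u]+\int V|u|^2dx$.

\begin{theorem}\label{th2}
There is a constant $K\ge1$, depending only on $d$, with the following property. Let $A\in L^1_{loc}(\R^d)$, let $O\subset\R^d$ be open, and let $V\in L^1_{loc}(O)$ be real, of arbitrary sign. Restrict the forms to functions with compact support in $O$. Then
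\begin{equation}\label{count}
\tfrac14\,N(K\h_W+V)\le N(\h_A+V)\le 4\,N(K^{-1}\h_W+V).
\end{equation}
In particular, for a weight $\rho\in L^1_{loc}(O)$, the inequality $\h_W\ge K\rho$ implies $\h_A\ge\rho$, which in turn implies $\h_W\ge\rho/K$.
\end{theorem}

Suppose next that $A\in L^2_{loc}(\R^d)$. Then $W\in L^1_{loc}$, by part (1) of Theorem~\ref{th1} with $u\in C_0^\infty$. For $0\le V\in L^1_{loc}(O)$ let
\[
H_A=(-\ii\nabla+A)^2+V,\qquad H_W=-\Delta+W+V
\]
be the Dirichlet operators in $L^2(O)$. We denote their min-max values by $\lambda_k(\cdot)$, $k\ge1$.

\begin{theorem}\label{th3}
For all $k\ge1$,
\begin{equation}\label{eig}
\lambda_k(H_A)\le K\lambda_{4k-3}(H_W),\qquad
\lambda_k(H_W)\le K\lambda_{4k-3}(H_A).
\end{equation}
If $O=\R^d$, then $H_A$ has purely discrete spectrum if and only if, for every $r>0$,
\begin{equation}\label{mol}
\inf_F\int_{Q\setminus F}(W+V)\,dx\to+\infty
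\end{equation}
as the closed cube $Q$ of side $r$ is translated to infinity. The infimum is taken over compact sets $F\subset Q$ with $\capa F\le\frac12\capa Q$. Here $\capa$ is the Wiener capacity, taken relative to the concentric open cube of side $2r$ if $d=2$.
\end{theorem}

\begin{remark}\rm
For the planar Aharonov--Bohm field of flux $2\pi\alpha$, scaling gives $W=c\sin^2(\pi\alpha)|x|^{-2}$. This is comparable with the weight of Laptev and Weidl \cite{LW}. For a polynomial field, $W$ is comparable with the familiar weight $m^2$, where $m=\sum_\nu|\partial^\nu B|^{1/(|\nu|+2)}$, with constants depending on $d$ and the degree. Indeed, triangles of size $r\le1/m(x)$ have flux $O(r^2m^2)$, which gives the upper bound. The lower bound follows from the equivalence of norms on polynomials, applied when $r$ is a small fixed multiple of $1/m(x)$.
\end{remark}

We turn to the waveguide of \cite{BEK}. Let $\Om=\R\times(0,\pi)$ and $\gamma=(-l,l)\times\{0\}$. Let $A=(a_1,a_2)\in L^1_{loc}(\overline\Om)$ be locally square integrable outside a locally finite set of points. We assume that, for some $0<\delta\le\frac12$,
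\begin{equation}\label{wall}
A(x)=0\quad\text{if}\quad\dist(x,\partial\Om)<2\delta .
\end{equation}
The two boundary layers are simply connected. Hence a gauge transformation achieves (\ref{wall}) whenever the field vanishes within distance $3\delta$ of the walls. The field may have unbounded support and may contain Aharonov--Bohm solenoids.

Extend $A$ to $\R^2$ so that it is $2\pi$-periodic in $x_2$, with $a_1$ even and $a_2$ odd in $x_2$. Let $W$ be the effective potential of this extension, and put
\[
\n_A[f]:=\int_\Om|Df|^2\,dx,\qquad
\n_W[v]:=\int_\Om\bigl(|\nabla v|^2+W|v|^2\bigr)\,dx .
\]
These forms are defined on the bounded functions in $W^{1,1}(\Om)$ that vanish for large $|x_1|$ and make the form finite. No boundary condition is imposed.

Let $M$ be the operator associated with the closure of the restriction of $\n_A$ to functions vanishing on $\partial\Om\setminus\gamma$. It has the magnetic Neumann condition on $\gamma$ and the Dirichlet condition elsewhere. Let $N_l$ be the dimension of its spectral subspace for $(-\infty,1)$. This number is non-decreasing in $l$, and $l_*:=\sup\{l\ge0:N_l=0\}$ is the critical half-length of the window. Finally, set
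\[
V_l:=\min\{l^2,1\}\,\mathbf 1_{\{|x_1|<l+1\}},\qquad
\kappa:=\inf\Bigl\{\n_W[v]:\int_{\Om\cap\{|x_1|<1\}}|v|^2dx=1\Bigr\}.
\]

\begin{theorem}\label{th4}
There are $c,C>0$, depending only on $\delta$, such that for all these fields and all $l>0$
\begin{equation}\label{wg}
\tfrac14\,N(\n_W-cV_l)\le N_l\le4\,N(\n_W-CV_l).
\end{equation}
Moreover,
\begin{equation}\label{crit}
c\min\{\kappa,1\}\le\min\{l_*^2,1\}\le C\min\{\kappa,1\}.
\end{equation}
\end{theorem}

\begin{remark}\label{rmAB}\rm
Take one solenoid of flux $2\pi\alpha$ at a point $p$ with $\dist(p,\partial\Om)\ge3\delta$, and let $\mu=\dist(\alpha,\Z)>0$. We check in Section 6 that $\kappa$ is comparable with $(\mu^{-1}+|p_1|)^{-1}$. Thus $\min\{l_*,1\}$ is of order $(\mu^{-1}+|p_1|)^{-1/2}$. The sufficient condition in \cite{BEK} covers half-lengths of order $(\mu^{-2}+|p_1|)^{-1}$.
\end{remark}

Below, $\|\cdot\|$ is the $L^2$ norm. Forms are extended to vector-valued functions by summing over the components. The letters $c,C$ denote positive constants which may change from line to line. They depend only on $d$ in Sections 3 and 4, and only on $\delta$ in Sections 5 and 6.

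\section{Proof of Theorem~\ref{th1}}

\subsection{Covariant differences}

Define parallel transport along segments and the corresponding shifts by
\begin{gather*}
U(x,y):=\exp\Bigl(\ii\int_0^1A(x+t(y-x))\cdot(y-x)\,dt\Bigr),\\
T_hu(x):=U(x,x+h)u(x+h),\qquad \Delta_h:=T_h+T_{-h}-2 .
\end{gather*}
For $A=0$ we write $T^0_h$ and $\Delta_h^0$. For almost all $x,y,z$,
\begin{equation}\label{hol}
U(x,y)U(y,z)=\ee^{\ii\Phi(x,y,z)}U(x,z).
\end{equation}
If $u\in\cC_A$, then along almost every segment the derivative of $t\mapsto T_{th}u(x)$ is $T_{th}(h\cdot Du)(x)$. Therefore
\begin{equation}\label{first}
\|T_hu-u\|\le|h|\,\|Du\|,\qquad|\nabla|u||\le|Du|\quad\text{a.e.}
\end{equation}

\begin{lemma}\label{lmdiff}
Let $u$ be bounded, measurable and compactly supported.
\begin{enumerate}
\item[(a)] If $L:=\sum_a\liminf_{n\to\infty}n^2\|T_{a/n}u-u\|^2$ is finite, where $a$ runs over the standard basis of $\R^d$, then $u\in\cC_A$ and $\|Du\|^2\le L$.
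\item[(b)] If $\int\|\Delta_hu\|^2|h|^{-d-2}dh$ is finite, then $u\in\cC_A$ and this integral equals $c_d\|Du\|^2$, where $c_d>0$ depends only on $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a unit vector $a$, the operators $T_{ra}$, $r\in\R$, form a strongly continuous unitary group $\ee^{\ii rP_a}$. As $r\to0$ we have $r^{-1}(U(x,x+ra)-1)\to\ii a\cdot A(x)$ in $L^1_{loc}$. Since $u$ is bounded, it follows that $r^{-1}(T_{ra}u-u)\to a\cdot Du$ in the sense of distributions. So if $u$ is in the domain of $P_a$, then $a\cdot Du=\ii P_au\in L^2$ and $a\cdot\nabla u\in L^1$.

Part (a) now follows from the spectral theorem and Fatou's lemma. For (b), the spectral theorem gives
\[
\int_0^\infty\|\Delta_{ra}u\|^2\frac{dr}{r^3}=\|P_au\|^2\int_0^\infty(2-2\cos s)^2\frac{ds}{s^3},
\]
where both sides are infinite if $u$ is not in the domain of $P_a$. Under the hypothesis they are finite for almost every $a$, in particular for a basis of $\R^d$. Integration over $a$ completes the proof.
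\end{proof}

The next lemma controls the non-linear errors in both parts of the theorem.

\begin{lemma}\label{lmmax}
Let $0\le g\in L^2(\R^d)$ and let $v\ge0$ be measurable. Put
\[
I(x,h):=|h|\int_0^1g(x+th)\,dt,\qquad
m(x,h):=\min\Bigl\{\frac{I(x,h)^2}{v(x)},\,v(x)\Bigr\},
\]
with $m=0$ where $v=0$. Then for every $a\in\R^d$
\[
\int_0^\infty\|m(\cdot,ra)\|^2\frac{dr}{r^3}\le C|a|^2\|g\|^2 .
\]
\end{lemma}

\begin{proof}
Let $g^*(x)=\sup_{r>0}r^{-1}I(x,ra)$. The Hardy--Littlewood maximal inequality on lines parallel to $a$ gives $\|g^*\|\le C|a|\,\|g\|$. Where $v>0$, splitting the integral at $r=v/g^*$ gives
\[
\int_0^\infty\min\Bigl\{\frac{r^4(g^*)^4}{v^2},v^2\Bigr\}\frac{dr}{r^3}=(g^*)^2 .\qedhere
\]
\end{proof}

\subsection{A Hardy inequality}

Here we prove part (1). Let $u\in\cC_A$, and put $v=|u|$, $g=|Du|$ and $Y=\im(\bar uDu)/|u|$, with $Y=0$ where $u=0$. Then $|Y|\le g$.

Consider a triangle with vertices $x_0,x_1,x_2$, and put $x_3=x_0$. For almost every triangle, $A$ is integrable and $u$ is absolutely continuous along its boundary. Write $v_j=v(x_j)$, $I_j=I(x_j,x_{j+1}-x_j)$ and $m_j=m(x_j,x_{j+1}-x_j)$. The variation of $v$ along the $j$-th side is at most $I_j$. We claim that
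\begin{equation}\label{tri}
v_0\,|\ee^{\ii\Phi}-1|\le\Bigl|\oint Y\cdot dx\Bigr|+96\,(m_0+m_1+m_2).
\end{equation}
We may assume $v_0>0$. Suppose first that $I_j>v_0/6$ for some $j$, and take the smallest such $j$. Then $|v_j-v_0|\le v_0/3$. Hence $m_j\ge v_0/48$, and (\ref{tri}) follows.

Otherwise $S:=I_0+I_1+I_2\le v_0/2$, and $|v-v_0|\le S$ on the whole boundary. In particular $u$ has no zeros there. The tangential component of $Y/v$ is that of $\nabla\arg u+A$, so $\Phi\equiv\oint v^{-1}Y\cdot dx$ modulo $2\pi$. Consequently
\[
v_0|\ee^{\ii\Phi}-1|\le\Bigl|\oint\frac{v_0}{v}\,Y\cdot dx\Bigr|
\le\Bigl|\oint Y\cdot dx\Bigr|+\frac{2S^2}{v_0}.
\]
In this case $m_j=I_j^2/v_j$ and $v_j\le3v_0/2$. So the last term is at most $9\sum_jm_j$, and (\ref{tri}) is proved.

In (\ref{W}) write $(h,y)=r(a,b)$, with $(a,b)$ on the unit sphere of $\R^{2d}$. The measure becomes $r^{-3}dr\,d\sigma(a,b)$. Square (\ref{tri}) for the triangle $(x,x+ra,x+rb)$, and integrate with respect to this measure and $dx$. After a translation in $x$, Lemma~\ref{lmmax} bounds the contribution of each $m_j$ by $C\|g\|^2$.

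As a function of $x$, the circulation of $Y$ has the Fourier transform $r\,\omega(r\xi)\cdot\widehat Y(\xi)$. Here $\omega(\xi)=\oint\ee^{\ii\xi\cdot z}dz$ is a vector, the integral being taken around the triangle $(0,a,b)$. Since $\oint dz=0$, we have $|\omega(\xi)|\le C|\xi|$. Integration along the sides $s\in\{a,b-a,-b\}$ also gives $|\omega(\xi)|\le C\sum_s\min\{1,|\xi\cdot s|^{-1}\}$. Therefore
\[
\int_0^\infty|\omega(r\xi)|^2\frac{dr}{r}\le C+C\sum_s\log_+\frac{|\xi|}{|\xi\cdot s|}.
\]
The integral of the right-hand side over the sphere is finite and does not depend on $\xi\ne0$. By Plancherel's theorem the circulation contributes at most $C\|Y\|^2$. We have shown that $\int W|u|^2dx\le C\|Du\|^2$. Together with (\ref{first}), this proves part (1).

\subsection{Construction of a gauge}

By a \emph{unit field} we mean a measurable map $e$ from $\R^d$ to the unit sphere of a separable complex Hilbert space. For such a field,
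\begin{equation}\label{unit}
|T_he-e|^2+|T_{-h}e-e|^2=-2\re\langle e,\Delta_he\rangle\le2|\Delta_he|
\end{equation}
pointwise. We measure the defect of $e$ and the size of the flux at scale $r$ by
\begin{align*}
\eta_r(e;x)^2&:=\av_{|h|<2r}|\Delta_he(x)|^2,\\
\beta_r(x)^2&:=\av_{|h|,|y|<2r}\bigl|\ee^{\ii\Phi(x,x+h,x+y)}-1\bigr|^2 .
\end{align*}
Note that $\eta_r\le4$.

\begin{lemma}\label{lmstep}
Let $e$ be a unit field with values in $\cK$, and let $r>0$. There is a unit field $e'$ with values in $\cK\oplus L^2(\R^d)$ such that, for $0<\theta\le\frac12$ and almost every $x$,
\begin{align}
|e'(x)-(e(x),0)|&\le C_1\,\eta_r(e;x),\label{s1}\\
\eta_{\theta r}(e';x)&\le C_1\theta^2\,\eta_r(e;x)+C_1\theta^{-d/2}\beta_r(x).\label{s2}
\end{align}
The constant $C_1$ depends only on $d$.
\end{lemma}

\begin{proof}
By scaling we may take $r=1$. Fix a real even function $\zeta\in C_0^\infty(\{|y|<1\})$ with $\|\zeta\|=1$. Define
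\[
g(x):=\int\zeta(x-z)^2\,U(x,z)e(z)\,dz\in\cK,\qquad
f(x):=\zeta(x-\cdot)\,U(x,\cdot)\in L^2(\R^d).
\]
Then $|g(x)|\le1$ and $|f(x)|=1$. We set $e'=\Psi(g,f)$, where
\[
\Psi(g,f):=(1-t+t^2)^{-1/2}\,(g,\,tf),\qquad t=1-|g|^2 .
\]
This is a unit field. The map $\Psi$ is Lipschitz on the product of the unit balls, and $\Psi(\lambda g,\lambda f)=\lambda\Psi(g,f)$ for $|\lambda|=1$.

Fix $x$, and write $\eta=\eta_1(e;x)$, $E(y)=T_ye(x)$ and $E_0=e(x)$. For $|h|\le1$ introduce the smooth functions
\[
G(h):=\int\zeta(h-y)^2E(y)\,dy,\qquad
F(h):=\zeta(x+h-\cdot)\,U(x,\cdot),
\]
and $P(h):=\Psi(G(h),F(h))$. Then $P(0)=e'(x)$. By (\ref{hol}), the vectors $T_hg(x)$ and $T_hf(x)$ are obtained from $G(h)$ and $F(h)$ by inserting the factor $\ee^{\ii\Phi(x,x+h,x+y)}$, where $x+y$ is the running variable. It follows that
\begin{equation}\label{err}
|T_he'(x)-P(h)|^2\le C\int_{|y|<2}\bigl|\ee^{\ii\Phi(x,x+h,x+y)}-1\bigr|^2dy .
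\end{equation}
The mean of the right-hand side over $|h|<2\theta$ is at most $C\theta^{-d}\beta_1(x)^2$.

It remains to study $P$. All $C^2$ norms below refer to the ball $|h|\le1$. By (\ref{unit}),
\[
\int_{|y|<2}|E(y)-E_0|^2dy\le C\eta .
\]
Hence $\|G-E_0\|_{C^2}\le C\eta^{1/2}$. Since $|E(y)|=1$, the function $t(h)=1-|G(h)|^2$ is a variance:
\[
t(h)=\int\zeta(h-y)^2|E(y)-E_0|^2dy-|G(h)-E_0|^2 .
\]
Therefore $\|t\|_{C^2}\le C\eta$. The $C^2$ norms of $G$ and $F$ are bounded, $0\le t\le1$, and $\eta\le4$. So the formula for $\Psi$ gives
\begin{equation}\label{PG}
\|P-(G,0)\|_{C^2}\le C\eta .
\end{equation}

The kernel $k_h(y)=\zeta(h-y)^2+\zeta(h+y)^2-2\zeta(y)^2$ is even in $y$ and has integral zero. It is supported in $|y|<2$ and bounded by $C|h|^2$. Thus
\begin{align*}
|G(h)+G(-h)-2G(0)|&=\frac12\Bigl|\int k_h(y)\,\Delta_ye(x)\,dy\Bigr|\le C|h|^2\eta,\\
|G(0)-E_0|&=\frac12\Bigl|\int\zeta(y)^2\Delta_ye(x)\,dy\Bigr|\le C\eta .
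\end{align*}
The second estimate and (\ref{PG}) prove (\ref{s1}). The first estimate and (\ref{PG}) give $|P(h)+P(-h)-2P(0)|\le C|h|^2\eta$. Together with (\ref{err}), this proves (\ref{s2}).
\end{proof}

\begin{lemma}\label{lmgauge}
For every $R>0$ there is a unit field $e:\R^d\to\ell^2$ such that, for all $v\in\cC_W$, the components of $ve$ belong to $\cC_A$ and
\begin{equation}\label{gauge}
\h_A[ve]\le C\bigl(\h_W[v]+R^{-2}\|v\|^2\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Fix $\theta\le\frac12$ with $C_1\theta\le\frac12$, and put $r_k=R\theta^k$. Start from $e_0=1$, and obtain $e_{k+1}$ from $e_k$ by Lemma~\ref{lmstep} with $r=r_k$. We regard all $e_k$ as maps into $\C\oplus L^2\oplus L^2\oplus\cdots$, which we identify with $\ell^2$.

By (\ref{s2}), the functions $a_k(x)=\eta_{r_k}(e_k;x)/r_k$ satisfy
\[
a_0\le4/R,\qquad a_{k+1}\le\tfrac12a_k+C\beta_{r_k}/r_k .
\]
Summing a geometric series under the integral sign shows that $\sum_k\beta_{r_k}^2/r_k^2\le CW$. Hence $\sum_ka_k^2\le C(W+R^{-2})$ almost everywhere.

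By (\ref{s1}), the fields $e_k$ converge almost everywhere on $\{W<\infty\}$. Their limit $e$ has unit length and satisfies $|e-e_k|\le Cr_k\sum_{j\ge k}\theta^{j-k}a_j$. Young's inequality for sequences gives
\begin{equation}\label{sq}
\sum_{k\ge0}r_k^{-2}\Bigl(|e(x)-e_k(x)|^2+\eta_{r_k}(e_k;x)^2\Bigr)\le C\bigl(W(x)+R^{-2}\bigr).
\end{equation}
On $\{W=\infty\}$ we put $e=e_0$. Every $v\in\cC_W$ vanishes almost everywhere on that set.

It suffices to prove (\ref{gauge}) for $v\ge0$, because the positive and negative parts of $\re v$ and $\im v$ belong to $\cC_W$ and their energies add up to $\h_W[v]$. Write $v_\pm(x)=v(x\pm h)$. Then
\[
\Delta_h(ve_k)=v\,\Delta_he_k+(\Delta_h^0v)\,T_{-h}e_k+(v_+-v)(T_he_k-T_{-h}e_k).
\]
Since $v_\pm\ge0$, we have $-v\le v_+-v\le v+\Delta_h^0v$. Hence
\[
|v_+-v|\le w+|\Delta_h^0v|,\qquad w:=\min\{|v_+-v|,v\}.
\]
By (\ref{unit}), $|T_he_k-T_{-h}e_k|\le2\min\{1,|\Delta_he_k|^{1/2}\}$. Moreover,
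\[
2w|\Delta_he_k|^{1/2}\le w^2/v+v|\Delta_he_k|\le m(x,h)+v|\Delta_he_k|,
\]
where $m$ is the function of Lemma~\ref{lmmax} for $g=|\nabla v|$. Altogether,
\begin{equation}\label{prod}
|\Delta_h(ve_k)|\le2v|\Delta_he_k|+3|\Delta_h^0v|+m(x,h).
\end{equation}

For $2r_{k+1}\le|h|<2r_k$ we use (\ref{prod}) and the bound
\[
\|\Delta_h(ve)\|\le4\|v(e-e_k)\|+\|\Delta_h(ve_k)\|.
\]
For $|h|\ge2R$ we use $\|\Delta_h(ve)\|\le4\|v\|$. Summing with the help of (\ref{sq}), we obtain
\[
\int\frac{\|\Delta_h(ve)\|^2}{|h|^{d+2}}\,dh
\le C\int(W+R^{-2})v^2dx+C\int\frac{\|\Delta_h^0v\|^2+\|m(\cdot,h)\|^2}{|h|^{d+2}}\,dh .
\]
The last integral is at most $C\|\nabla v\|^2$, by Plancherel's theorem and Lemma~\ref{lmmax}. Lemma~\ref{lmdiff}(b), applied to each component of $ve$, completes the proof.
\end{proof}

\subsection{Reduction to two components}

Part (2) of Theorem~\ref{th1} is the case $n=1$ of statement (a) below.

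\begin{lemma}\label{lmtwo}
The following statements hold with $C$ independent of $n$.
\begin{enumerate}
\item[(a)] Given $v_1,\dots,v_n\in\cC_W$, there is a unit field $s:\R^d\to\C^2$ such that $v_js\in\cC_A\oplus\cC_A$ and $\sum_j\h_A[v_js]\le C\sum_j\h_W[v_j]$.
\item[(b)] Given $u_1,\dots,u_n\in\cC_A$, there is a unit field $s:\R^d\to\C^2$ such that $u_js\in\cC_W\oplus\cC_W$ and $\sum_j\h_W[u_js]\le C\sum_j\h_A[u_j]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi_1,\xi_2,\dots$ be independent standard complex Gaussian vectors in $\C^2$. Then $|\xi_1|^2$ has the density $t\ee^{-t}$, so that $\E|\xi_1|^2=2$ and $\E|\xi_1|^{-2}=1$. For $a\in\ell^2$ put
\[
Xa:=\sum_ia_i\xi_i,\qquad \Pi(a):=|a|\,\frac{Xa}{|Xa|},\qquad\Pi(0):=0 .
\]
For each $a$ these vectors are defined almost surely. By Fubini's theorem we may apply $\Pi$ to the values of a given measurable field. We have $|\Pi(a)|=|a|$ and $\Pi(\lambda a)=\lambda\Pi(a)$ for $\lambda\in\C$. For $a\ne0$,
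\[
|\Pi(a)-\Pi(b)|\le|a-b|+2|a|\,\frac{|X(a-b)|}{|Xa|}.
\]
Write $a-b=\lambda a+a'$ with $a'\perp a$. Then $Xa'$ is centred and independent of $Xa$, whence
\[
\E\,\frac{|a|^2|X(a-b)|^2}{|Xa|^2}=|\lambda a|^2+2|a'|^2\le2|a-b|^2 .
\]
It follows that
\begin{equation}\label{lip}
\E|\Pi(a)-\Pi(b)|^2\le15\,|a-b|^2,\qquad a,b\in\ell^2 .
\end{equation}

To prove (a), choose $R$ so large that $R^{-2}\|v_j\|^2\le\|\nabla v_j\|^2$ for all $j$. Take $e$ from Lemma~\ref{lmgauge} and put $s=\Pi(e)$. Then $T_h(v_js)=\Pi(T_h(v_je))$. By (\ref{lip}), (\ref{first}) and (\ref{gauge}),
\[
\E\|(T_h-1)(v_js)\|^2\le15\|(T_h-1)(v_je)\|^2\le C|h|^2\,\h_W[v_j].
\]
Fatou's lemma and Lemma~\ref{lmdiff}(a) show that almost surely $v_js\in\cC_A\oplus\cC_A$, and that $\E\,\h_A[v_js]\le C\h_W[v_j]$. We sum over $j$ and choose a realisation for which the sum does not exceed its mean.

To prove (b), recall that $|u_j|\in\cC_W$ and $\h_W[|u_j|]\le C\h_A[u_j]$ by part (1) of the theorem. Choose $R$ and $e$ as above for the functions $|u_j|$, and put $s=\Pi(\bar e)$. For $u=u_j$ the transport factors cancel in $T_h^0(u\bar e)=T_hu\,\overline{T_he}$. Hence, pointwise,
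\begin{align*}
|(T_h^0-1)(u\bar e)|&\le|T_hu-u|+|u|\,|T_he-e|\\
&\le2|T_hu-u|+|(T_h-1)(|u|e)| .
\end{align*}
So $\|(T^0_h-1)(u\bar e)\|^2\le C|h|^2\h_A[u]$. The preceding argument with $T^0_h$ in place of $T_h$ gives $\E\|\nabla(us)\|^2\le C\h_A[u]$. Also $\int W|us|^2dx=\int W|u|^2dx\le C\h_A[u]$. We conclude as in (a).
\end{proof}

\section{Proofs of Theorems~\ref{th2} and~\ref{th3}}

Let $K\h_W+V$ be negative definite on a space $L$ of dimension $n$. The form $\h_W$ is positive definite, so $L$ has an $\h_W$-orthonormal basis. Apply Lemma~\ref{lmtwo}(a) to this basis. The non-negative form $v\mapsto\h_A[vs]$ then has trace at most $Cn$ with respect to $\h_W$. Hence
\[
\h_A[vs]\le2C\,\h_W[v]
\]
on a subspace $L'\subset L$ of dimension at least $n/2$.

The map $v\mapsto vs$ is linear and preserves the modulus. So it is injective, and it preserves the support and the integral $\int V|v|^2dx$. If $K\ge2C$, the direct sum of two copies of $\h_A+V$ is negative definite on the image of $L'$. The negative index is additive under direct sums, and therefore $2N(\h_A+V)\ge n/2$. This is the first inequality in (\ref{count}).

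For the second, start from a space on which $\h_A+V$ is negative definite. The form $\h_A$ is positive definite by (\ref{first}). We repeat the argument with an $\h_A$-orthonormal basis and Lemma~\ref{lmtwo}(b). This proves Theorem~\ref{th2}.

Under the assumptions of Theorem~\ref{th3}, our test functions are exactly the bounded functions in $H^1$ with compact support in $O$. By mollification they lie in the form closures of $C_0^\infty(O)$, so they form cores for $H_A$ and $H_W$.

If $\lambda>K\lambda_{4k-3}(H_W)$, then $N(K\h_W+V-\lambda)\ge4k-3$, because $V\le KV$. By (\ref{count}), the integer $N(\h_A+V-\lambda)$ is at least $k$. If $\lambda>\lambda_{4k-3}(H_A)$, then in the same way
\[
N(\h_W+V-K\lambda)\ge N(K^{-1}\h_W+V-\lambda)\ge k .
\]
This proves (\ref{eig}). In particular, $H_A$ has purely discrete spectrum if and only if $H_W$ has. Molchanov's criterion, in the form given by Maz'ya and Shubin \cite{MS}, states that for $0\le q\in L^1_{loc}(\R^d)$ the spectrum of $-\Delta+q$ is purely discrete if and only if (\ref{mol}) holds with $q$ in place of $W+V$. Theorem~\ref{th3} follows.

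For the waveguide we need the same comparison on the strip.

\begin{lemma}\label{lmstrip}
There is an absolute constant $K'$ such that, for every bounded real function $V$ on $\Om$,
\[
\tfrac14N(K'\n_W+V)\le N(\n_A+V)\le4N(\n_W/K'+V).
\]
\end{lemma}

\begin{proof}
By the preceding proof, it is enough to establish Lemma~\ref{lmtwo} for $\n_A$ and $\n_W$. The one-form $A$ and the function $W$ are invariant under reflections in the lines $x_2\in\pi\Z$.

Extend $v_1,\dots,v_n$ evenly across these lines. Multiply them by a cut-off $\chi(x_2)\in[0,1]$ which equals $1$ on $[0,k\pi]$, vanishes outside $[-k\pi,2k\pi]$ and satisfies $|\chi'|\le1/k$. For large integers $k$,
\[
\sum_j\h_W[\chi v_j]\le\sum_j\bigl(6k\,\n_W[v_j]+6k^{-1}\|v_j\|_{L^2(\Om)}^2\bigr)\le7k\sum_j\n_W[v_j].
\]
Apply Lemma~\ref{lmtwo}(a) to the functions $\chi v_j$. On one of the $k$ copies of $\Om$ in $0<x_2<k\pi$, the total magnetic energy of the functions $v_js$ is at most $7C\sum_j\n_W[v_j]$. Reflecting this copy back onto $\Om$ gives (a) for the strip. The proof of (b) is identical.
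\end{proof}

\section{Absence of the discrete spectrum}

Here we prove the upper bound in (\ref{wg}) and the lower bound in (\ref{crit}). Let $\q[u]=\n_A[u]-\|u\|^2$ on functions vanishing on $\partial\Om\setminus\gamma$, so that $N_l=N(\q)$. Put $\varphi=\sin x_2$.

Given such a function $u$, set $f=u/\varphi$ for $\delta<x_2<\pi-\delta$. Extend $f$ to $\Om$ by even reflection in the lines $x_2=\delta$ and $x_2=\pi-\delta$. By (\ref{wall}), this at most doubles its magnetic energy. We shall show that
\begin{equation}\label{low}
\q[u]\ge c\Bigl(\n_A[f]-C\int_\Om V_l|f|^2dx\Bigr).
\end{equation}
The map $u\mapsto f$ is linear, and by (\ref{low}) it is injective on any space where $\q$ is negative definite. Hence $N_l\le N(\n_A-CV_l)$, and Lemma~\ref{lmstrip} gives the upper bound in (\ref{wg}).

On the middle part of the strip we integrate the identity
\begin{equation}\label{gs}
|D(\varphi f)|^2-|\varphi f|^2=\varphi^2|Df|^2+\partial_2\bigl(\varphi\varphi'|f|^2\bigr).
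\end{equation}
It produces the term $-\cot\delta\int|u|^2dx_1$ on each of the two bounding lines.

In the boundary layers $A=0$. There we use the following fact. If $k^2\ge-1$, then the minimum of $\int_0^\delta(|w'|^2+k^2|w|^2)$ over functions with $w(0)=b$ and $w(\delta)=t$ equals
\begin{equation}\label{ode}
k\coth(k\delta)\,(|b|^2+|t|^2)-\frac{2k}{\sinh(k\delta)}\re(\bar bt).
\end{equation}
With $k=\ii$ and $b=0$, this shows that the upper layer compensates the term on the line $x_2=\pi-\delta$. Now let $b=u(\cdot,0)$ and $t=u(\cdot,\delta)$. We have obtained
\begin{gather*}
\q[u]\ge c\,\n_A[f]+\q_-,\\
\q_-:=\int_{0<x_2<\delta}(|\nabla u|^2-|u|^2)\,dx-\cot\delta\int_\R|t|^2dx_1 .
\end{gather*}

Suppose first that $l\le l_0$, where $l_0\le1$ will be chosen small in terms of $\delta$. Take the Fourier transform in $x_1$ and apply (\ref{ode}) with $k^2=\xi^2-1$. The function $k\coth(k\delta)$ is at least $\cot\delta$ and at least $c|\xi|$, while $k/\sinh(k\delta)$ is a Schwartz function of $\xi$. Hence
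\[
\q_-\ge c\int|\xi|\,|\widehat b|^2d\xi-2\int_{-l}^l|b|\,|\psi*t|\,dx_1
\]
for a Schwartz function $\psi$ depending only on $\delta$.

Since $b$ is supported in $[-l,l]$, we have $|\widehat b|^2\le l\|b\|^2/\pi$. So the frequencies $|\xi|\le\pi/(4l)$ carry at most half of $\|b\|^2$, and the first integral is at least $c\|b\|^2/l$. By the Cauchy--Schwarz inequality,
\[
\q_-\ge-Cl\int_{-l}^l|\psi*t|^2dx_1\ge-Cl^2\int_\R\frac{|t|^2}{1+x_1^2}\,dx_1 .
\]
The trace inequality and the one-dimensional Hardy inequality, applied to $|f|$, bound the last integral by $C\n_A[f]+C\int_{|x_1|<1}|f|^2dx$. This proves (\ref{low}) if $l_0$ is small enough.

Now let $l>l_0$. We discard $|\partial_1u|^2$ and apply (\ref{ode}) with $k=\ii$ for each $x_1$. Since $b=0$ outside the window, this gives $\q_-\ge-C\int_{-l}^l|t|^2dx_1$. For every $\varepsilon>0$,
\[
|t(x_1)|^2\le\int_0^\pi\bigl(\varepsilon\,|\partial_2|f||^2+C_\varepsilon|f|^2\bigr)\,dx_2 .
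\]
Taking $\varepsilon$ small, we obtain (\ref{low}) in this case too.

Finally, let $\kappa>0$ and $l\le1$. The Poincar\'e inequality gives
\[
\int_\Om V_l|v|^2dx\le Cl^2\Bigl(\n_W[v]+\int_{|x_1|<1}|v|^2dx\Bigr)\le Cl^2(1+\kappa^{-1})\,\n_W[v].
\]
By the upper bound in (\ref{wg}), $N_l=0$ whenever $l^2\le c\min\{\kappa,1\}$. This is the lower bound in (\ref{crit}).

\section{Presence of eigenvalues}

It remains to prove the opposite bounds. Let $a=\min\{l,\delta\}$ and $J=\{j\in\Z:|j|\le l-a\}$. Fix a real function $g\in C_0^\infty((-1,1)^2)$ with $\int g(t,0)\,dt=1$. For $j\in J$ put
\[
Q_j:=(j-\tfrac12,j+\tfrac12)\times(0,\delta),\qquad
g_j(x):=a\,g\Bigl(\frac{x_1-j}{a},\frac{x_2}{a}\Bigr).
\]
In $\Om$ the function $g_j$ vanishes outside $Q_j$. Its trace vanishes outside $\gamma$, and $\|g_j\|_{H^1}\le Ca$.

Given $f$ in the domain of $\n_A$, let $f_j$ be its mean over $Q_j$. We use the trial function
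\[
u:=\varphi f+\varepsilon\sum_{j\in J}f_jg_j .
\]
By (\ref{gs}), $\q[\varphi f]\le\n_A[f]$. On $Q_j$ we have $A=0$. For the sesquilinear form of $\q$, integration by parts and the Poincar\'e inequality give
\[
\q[\varphi,g_j]=-\int_\gamma g_j\,dx_1=-a^2,\qquad
|\q[\varphi(f-f_j),g_j]|\le Ca\|\nabla f\|_{L^2(Q_j)} .
\]
Since $\q[g_j]\le Ca^2$, a small fixed $\varepsilon$ yields
\[
\q[u]\le C\,\n_A[f]-ca^2\sum_{j\in J}|f_j|^2 .
\]

The rectangles $\Om\cap\{|x_1-j|<3\}$, $j\in J$, cover $\Om\cap\{|x_1|<l+1\}$ with bounded multiplicity. Apply the Poincar\'e inequality to $|f|$ on these rectangles and to $f$ on the sets $Q_j$. We find
\[
\int_\Om V_l|f|^2dx\le Ca^2\Bigl(\n_A[f]+\sum_{j\in J}|f_j|^2\Bigr).
\]
Consequently $\q[u]\le C\bigl(\n_A[f]-c\int V_l|f|^2dx\bigr)$. The map $f\mapsto u$ is linear, so $N_l\ge N(\n_A-cV_l)$. Lemma~\ref{lmstrip} now gives the lower bound in (\ref{wg}).

If $l\le1$ and $cl^2>\kappa$, then $\n_W-cV_l$ takes a negative value, and hence $N_l\ge1$. This gives the upper bound in (\ref{crit}) and completes the proof of Theorem~\ref{th4}.

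\medskip

We close by verifying Remark~\ref{rmAB}. The reflected solenoids lie on one vertical line and have alternating signs. So almost every triangle has flux $0$ or $\pm2\pi\alpha$. For $x\in\Om$ the nearest solenoid is $p$. Therefore $W\le C\mu^2|x-p|^{-2}$ in $\Om$, and $W\ge c\mu^2|x-p|^{-2}$ in the disc $\mathcal B=\{|x-p|<\delta/4\}$.

The function $\min\{1,|x-p|^\mu\}$, cut off slowly at infinity, shows that $\kappa\le C\mu$. For $|p_1|\ge4$, the function $(1-2|x_1/p_1|)_+$ shows that $\kappa\le C/|p_1|$.

Conversely, let $\n_W[v]<\infty$. On almost every ray from $p$ the lower limit of $|v|$ at $p$ is zero, and hence
\[
\mu|v(\rho)|^2\le\int_0^\rho\bigl(|\partial_rv|^2+\mu^2r^{-2}|v|^2\bigr)\,r\,dr,\qquad\rho<\delta/4 .
\]
Thus $\mu\int_{\mathcal B}|v|^2dx\le C\n_W[v]$. The Poincar\'e inequality along the strip now gives
\[
\int_{|x_1|<1}|v|^2dx\le C\int_{\mathcal B}|v|^2dx+C(1+|p_1|)\,\n_W[v]
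\le C(\mu^{-1}+|p_1|)\,\n_W[v],
\]
which is the required lower bound on $\kappa$.

\end{document}
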